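\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}

\title{Worst-Case Expander Pruning as Fast as Amortized Pruning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $m$-edge $\phi$-expander that loses edges one at a time. Meierhans, Probst Gutenberg and Saranurak showed how to maintain an induced $\Omega(\phi/\log^4 m)$-expander by pruning $\tilde O(1/\phi^2)$ vertices in $\tilde O(1/\phi^2)$ worst-case time per deletion.

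We give a deterministic algorithm with worst-case update time $O(\log m/\phi^2)$. It prunes $O(1/\phi)$ vertices per deletion, maintains a $\phi/25$-expander, and supports $\Omega(\phi m)$ deletions. Recourse and expansion are optimal up to constants, and the time spent on every single update matches the amortized bound of Saranurak and Wang. The algorithm needs no batching, background computation or dynamic trees.

We also obtain worst-case update time $O(\log^2 m/\phi)$, which is optimal up to the logarithmic factors. This second algorithm uses preprocessing, loses a factor $O(\log^2 m)$ in expansion, and prunes edges. On graphs of polylogarithmic degree it also yields vertex pruning.
\end{abstract}

\section{Introduction}

A graph is a $\phi$-expander if every vertex set $S$ holding at most half of the volume has at least $\phi\vol(S)$ leaving edges. A few deletions can destroy this property, but only locally. \emph{Expander pruning} is the task of growing a small vertex set $A$, as deletions arrive, so that the graph outside $A$ remains an expander.

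The benchmark is the algorithm of Saranurak and Wang \cite{SW19}, which improved on \cite{NSW17}. After $t\le\phi m/10$ deletions it has pruned volume $O(t/\phi)$, has spent time $O(t\log m/\phi^2)$, and retains a $\phi/6$-expander. These bounds are amortized, and one deletion may cause almost all of the work and the pruning.

Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} gave the first algorithm with small worst-case \emph{recourse}, the number of vertices pruned in one update. Their worst-case time and recourse are both $\tilde O(1/\phi^2)$, their expansion is $\Omega(\phi/\log^4 m)$, and they allow $\tilde\Omega(\phi m)$ deletions.\footnote{Tildes hide factors polylogarithmic in $m$.} To our knowledge these are the best published worst-case bounds for general expanders. Each of the four is weaker than its counterpart in \cite{SW19}.

\begin{question}\label{q:1}
Can the time, recourse and expansion of \cite{SW19} be guaranteed at every update?
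\end{question}

Both algorithms also spend time quadratic in $1/\phi$ per deletion, although only about $1/\phi$ vertices have to be pruned.

\begin{question}\label{q:2}
Can the update time be made nearly linear in $1/\phi$?
\end{question}

\paragraph{Our Contribution.} Our main result answers Question~\ref{q:1}. Throughout, $D$ is the set of edges deleted so far.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $m$-edge $\phi$-expander $G=(V,E)$ and an online sequence of at most $\phi m/10^4$ edge deletions, grows an initially empty set $A\subseteq V$ such that:
\begin{enumerate}
\item every deletion takes worst-case time $O(\log m/\phi^2)$ and adds $O(1/\phi)$ vertices to $A$;
\item after $t$ deletions, $\vol_G(A)\le 252\,t/\phi$;
\item after every deletion, $(G\setminus D)[V\setminus A]$ is a $\phi/25$-expander, even with volumes measured in the initial graph $G$.
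\end{enumerate}
Initialization consists of setting $O(m)$ words to zero.
\end{theorem}

For Question~\ref{q:2} we allow preprocessing and prune edges, so the maintained expander is a subgraph that need not be induced.

\begin{theorem}\label{thm:fast}
Given an $m$-edge $\phi$-expander $G$ undergoing edge deletions, one can explicitly maintain a decremental subgraph $W\subseteq G\setminus D$, initially equal to $G$, with the guarantees in any one row below. Time and recourse are worst-case per deletion, and recourse counts the edges removed from $W$.
\begin{center}\small\upshape
\begin{tabular}{llllll}
 & preprocessing & update time & recourse & expansion & deletions\\ \hline
(a) & $O(m)$ & $O(\log m/\phi^2)$ & $O(1/\phi)$ & $\Omega(\phi)$ & $\Omega(\phi m)$\\
(b) & $\mathrm{poly}(m)$ & $O(\log^2 m/\phi)$ & $O(\log^2 m/\phi)$ & $\Omega(\phi/\log^2 m)$ & $\Omega(\phi m/\log m)$\\
(c) & $m^{1+o(1)}$ & $\tilde O(1/\phi)$ & $\tilde O(1/\phi)$ & $\tilde\Omega(\phi)$ & $\tilde\Omega(\phi m)$
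\end{tabular}
\end{center}
Only the preprocessing in (c) is randomized. It succeeds with high probability, and the guarantees then hold for every deletion sequence.
\end{theorem}

If $G$ has maximum degree $\Delta_G$, then in (b) and (c) we may prune the vertex set $A=V\setminus V(W)$. The graph $(G\setminus D)[V\setminus A]$ contains $W$, and each of its vertices has degree in $G$ at most $\Delta_G$ times its degree in $W$. So we lose only a factor $\Delta_G$ in expansion. For polylogarithmic degrees, the main theorem of \cite{MPS25} therefore holds, after preprocessing, with $\tilde O(1/\phi)$ in place of $\tilde O(1/\phi^2)$.

\paragraph{Optimality and What Remains Open.} Join a constant-degree expander on $\lceil k/\phi\rceil$ vertices to a much larger one by a matching of $k$ edges. The result is an $\Omega(\phi)$-expander, and deleting the matching forces the small part to be pruned. For $k=1$, this shows that recourse $\Omega(1/\phi)$ is necessary, and hence so is time $\Omega(1/\phi)$ for explicit output.

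The same example explains why Theorem~\ref{thm:main} omits the bound $|E(A,V\setminus A)|=O(t)$ of \cite{SW19}. For large $k$, an algorithm with recourse $O(1/\phi)$ has at some time pruned between one and two thirds of the small part. At that time $\Omega(k/\phi)$ edges leave $A$.

The ideal statement would combine update time $\tilde O(1/\phi)$ with all other guarantees of Theorem~\ref{thm:main}. That theorem gives this for $\phi\ge 1/\mathrm{polylog}(m)$. We do not prove it for smaller $\phi$.

\paragraph{Related Work.} Worst-case pruning is used for dynamic sparsifiers \cite{BBP22,MPS25}, and in the recent algorithms for connectivity, minimum spanning tree and $2$-edge connectivity of \cite{MPY26}. Haeupler and Roeyskoe \cite{HR25} obtain worst-case pruning that also preserves routing structure, for a specially designed family of graphs.

\section{Overview}

\paragraph{Review: Two Kinds of Flow.} In \cite{SW19}, each deleted edge injects $\Theta(1/\phi)$ units of flow and each vertex absorbs about its degree. The flow is routed by push-relabel \cite{GT88} with bounded height \cite{HRW17}, and it certifies expansion away from the region where it gets stuck. In \cite{MPS25}, this region is removed slowly. Each of its vertices emits flow proportional to its degree, which certifies that it is still well attached. When an edge is deleted, its flow is backtracked to vertices without incoming flow, and these can be pruned safely.

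We use both ideas. In \cite{MPS25} they are combined through logarithmically many rebuilt levels. We instead run two push-relabel processes on the \emph{initial} graph and never rebuild.

\paragraph{Push-Relabel with Worst-Case Time.} Flow moves in packets of initial mass $1$. Whenever a packet inspects an arc that it cannot use, it leaves mass $1/h$ behind, where $h=\Theta(\log m/\phi)$. Labels are $O(h)$, so a packet survives $O(h)$ such steps and pushes, and a vertex collects mass $O(\deg(v))$ in total. Tying labels to stored load is in the spirit of worst-case edge orientation algorithms \cite{KKPS14}.

Packets of type $1$ are created by deletions. A vertex $v$ absorbs the first $\deg(v)$ of them that reach it, and answers each with $30$ packets of type $2$. Thus $v$ is a net emitter before its first label $\ell_1(v)$ starts to rise. Packets of type $2$ create nothing, so a deletion causes only $O(1/\phi)$ packets.

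\paragraph{Stopping at the Sum of the Labels.} Since the processes run on the initial graph, we must keep them from sending flow through pruned vertices. Our key idea is to give both types the same edge capacity and to stop relabeling $v$ once $\ell_1(v)+\ell_2(v)=3h$. We then call $v$ \emph{top}.

Suppose that a non-top vertex $u$ pushes a packet to a top vertex $v$. Then $u$ is higher than $v$ in one label and lower in the sum, so it is at least two levels lower in the other label. The other type therefore saturates the edge from $v$ to $u$. Up to one unit, \emph{a push into a top vertex only cancels flow}. Hence a top vertex without significant inflow never acquires any, and we can prune it. Moreover, the sources of type $2$ are spread out, so expansion keeps $\ell_2$ below $2h$. Every top vertex thus has large $\ell_1$, as the first certificate requires.

\paragraph{Backtracking with a Toll.} A packet at a top vertex walks backwards along incoming flow. This flow may contain long paths and cycles. We charge the packet a $\Theta(\phi)$ fraction of its mass per backward step, so that it becomes negligible after $O(\log m/\phi)$ such steps. Only $O(1/\phi)$ mass is ever backtracked along an arc, so its tolls sum to $O(1)$, which the emission covers.

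\paragraph{Faster Updates.} For Theorem~\ref{thm:fast}, we embed an expander with only $\Theta(\phi m)$ vertices into $G$ and apply Theorem~\ref{thm:main} to it. Pruning an embedded expander is a known technique \cite{Chu21,BPS21}. Here we arrange that the embedding covers all of $G$ by connected pieces of size $\tilde O(1/\phi)$, and we output the union of the surviving pieces.

\section{Preliminaries}

\paragraph{Graphs.} Input graphs are undirected, connected and loopless, and may have parallel edges. We write $d(v)$ for the degree of $v$ in the initial graph $G$ and $\vol(S)=\sum_{v\in S}d(v)$. So $G$ is a $\phi$-expander if $|E_G(S,V\setminus S)|\ge\phi\vol(S)$ whenever $\vol(S)\le m$. We have $\phi\le1$, and we assume $\phi m\ge10^4$, since otherwise no deletion has to be processed. We work on a word RAM with $O(\log m)$-bit words.

\paragraph{Flows.} Each edge $\{u,v\}$ gives two \emph{arcs} $(u,v)$ and $(v,u)$, and parallel edges give distinct arcs. A flow is a function on arcs with $f(u,v)=-f(v,u)$. Changing one of these values changes the other accordingly. The \emph{net outflow} of a vertex or a set is the sum of $f$ over the arcs leaving it.

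\paragraph{Embedding Tools.} The following facts are needed only in Section~\ref{sec:fast}. A graph has \emph{edge expansion} $\alpha$ if every set $S$ of at most half of its vertices has at least $\alpha|S|$ leaving edges.

\begin{fact}[see \cite{CGL20}]\label{f:exp}
For every $N$, an $N$-vertex graph of maximum degree $O(1)$ and edge expansion $\Omega(1)$ can be constructed deterministically in time $O(N)$.
\end{fact}

\begin{fact}[Short flow paths, {\cite[Theorem 18]{LR99}}]\label{f:lr}
In an $N$-vertex graph of maximum degree $O(1)$ and edge expansion $\alpha$, there are random $x$--$y$ paths $P_{xy}$, one for each pair of vertices, of length $O(\log N/\alpha)$, such that $\sum_{x,y}\Pr[e\in P_{xy}]=O(N\log N/\alpha)$ for every edge $e$.
\end{fact}

Such distributions, with polynomial support, can be found in polynomial time by solving the multicommodity flow linear program on a layered copy of the graph.

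\begin{fact}[Cut-matching game, \cite{KRV09}]\label{f:krv}
Let $r\le 2m$ be even. There is a randomized player that proposes a bisection of $[r]$ in each of $O(\log^2 m)$ rounds, using time $\tilde O(r)$. If every proposal is answered by an arbitrary perfect matching across it, then the union of the matchings has edge expansion $\Omega(1)$ with high probability.
\end{fact}

\begin{fact}[\cite{CKL22}]\label{f:mcf}
In a network with $O(m)$ arcs and polynomially bounded integer data, an integral minimum-cost flow can be computed in time $m^{1+o(1)}$ with high probability.
\end{fact}

\section{Worst-Case Expander Pruning via Two Labelings}

In this section we prove Theorem~\ref{thm:main}. We fix
\[
C=\lceil 62/\phi\rceil\le 63/\phi,\qquad h=\lceil 16\ln(2m)/\phi\rceil .
\]
These choices ensure
\begin{equation}\label{eq:par}
(C-1)\phi-30\ge C\phi/2\qquad\text{and}\qquad(1+\phi/8)^h\ge 2m .
\end{equation}

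\subsection{The Algorithm}

\paragraph{Data structure description.} The algorithm always works on the initial graph $G$. Deleted edges and pruned vertices stay in its data structures, and packets may still visit them. For each type $i\in\{1,2\}$ it stores a flow $f_i$ and a counter $n_i(v)$ at every vertex. It also stores a counter $a(v)\le d(v)$. All of these start at zero. We write $f=f_1+f_2$ and use the following terms.
\begin{itemize}
\item The type-$i$ \emph{label} of $v$ is $\ell_i(v)=\lfloor n_i(v)/d(v)\rfloor$.
\item The arcs leaving $v$ are numbered $0,\dots,d(v)-1$. The \emph{current} type-$i$ arc of $v$ has number $n_i(v)\bmod d(v)$.
\item A vertex $v$ is \emph{active} if $a(v)=d(v)$, and \emph{top} if $\ell_1(v)+\ell_2(v)=3h$.
\item An arc $(u,v)$ is \emph{$i$-saturated} if $f_i(u,v)>C-1$, and \emph{heavy} if $f(u,v)\ge1$.
\end{itemize}
Each vertex keeps a doubly linked list of the heavy arcs entering it.

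A call $\textsc{Route}(v,i)$ in Algorithm~\ref{alg} creates a \emph{packet} of type $i$ and mass $s=1$ at $v$, and moves it until its mass is zero. When $s$ decreases, we say that the lost mass is \emph{left at} the vertex where the step began. The \emph{toll} $\tau(s)$ is $s/C$ rounded up to a multiple of $\eta=1/(hCm)$. It is charged only when $s\ge1/m$, so
\[
s/C\le\tau(s)\le 2s/C .
\]
All masses and flow values are multiples of $\eta$. We refer to the six kinds of steps by the names in the pseudocode.

\begin{algorithm}[ht]
\caption{Pruning with two labelings}\label{alg}
\DontPrintSemicolon
\SetKwProg{Proc}{Procedure}{}{}
\Proc{$\textsc{Delete}(\{u,v\})$}{
 call $\textsc{Route}(u,1)$ and $\textsc{Route}(v,1)$, $2C$ times each\;
}
\Proc{$\textsc{Route}(v,i)$}{
 $s\gets1$\;
 \While{$s>0$}{
  \uIf{$i=1$ and $v$ is not active}{
   $a(v)\gets a(v)+1$;\ \ $s\gets0$ \tcp*{settle}
   call $\textsc{Route}(v,2)$ $30$ times\;
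  }
  \uElseIf{$v$ is not top}{
   let $(v,u)$ be the current type-$i$ arc of $v$\;
   \uIf{$\ell_i(v)>\ell_i(u)$ and $(v,u)$ is not $i$-saturated}{
    $f_i(v,u)\gets f_i(v,u)+s$;\ \ $v\gets u$ \tcp*{push}
   }
   \Else{
    $n_i(v)\gets n_i(v)+1$;\ \ $s\gets\max\{0,s-1/h\}$ \tcp*{advance}
   }
  }
  \uElseIf{$s<1/m$}{
   $s\gets0$ \tcp*{drop}
  }
  \uElseIf{some arc $(u,v)$ is heavy}{
   $s\gets s-\tau(s)$;\ \ $f_i(v,u)\gets f_i(v,u)+s$;\ \ $v\gets u$ \tcp*{backtrack}
  }
  \Else{
   $A\gets A\cup\{v\}$;\ \ $s\gets0$ \tcp*{prune}
  }
 }
}
\end{algorithm}

\begin{observation}\label{obs}
The following hold throughout.
\begin{enumerate}
\item Labels never decrease, and $\ell_1+\ell_2\le3h$. A top vertex stays top, and every vertex of $A$ is top. An inactive vertex has $\ell_1=0$.
\item A deletion creates $4C$ packets of type $1$ and at most $120C$ of type $2$. At most $m$ packets are created overall, and each makes at most $h$ advances.
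\item The net $f_i$-outflow of $v$ is the type-$i$ mass created at $v$, minus the type-$i$ mass left at $v$ or currently located there.
\item $|f_i|\le C$ on every arc.
\end{enumerate}
\end{observation}
\begin{proof}
The first three items follow from the pseudocode and $124C\cdot\phi m/10^4\le m$. For the last, a push adds at most $1$ to an arc with $f_i\le C-1$. Before a backtrack from $v$ to $u$ we have $f_i(v,u)=f(v,u)-f_{3-i}(v,u)\le-1+C$, and again at most $1$ is added.
\end{proof}

\subsection{Analysis of the Labels}

Call an arc $(u,v)$ \emph{$i$-steep} if
\begin{itemize}
\item $\ell_i(u)\ge\ell_i(v)+2$, or
\item $\ell_i(u)=\ell_i(v)+1$, $u$ is not top, and $(u,v)$ has a smaller number than the current type-$i$ arc of $u$.
\end{itemize}

\begin{invariant}\label{inv}
For both types $i$, every $i$-steep arc is $i$-saturated.
\end{invariant}

We first derive the main consequence of the invariant, which is also used in its inductive proof.

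\begin{claim}\label{clm:key}
Suppose that Invariant~\ref{inv} currently holds and that $v$ is top. An arc $(u,v)$ is not heavy if, for some $i$, either $\ell_i(u)\ge\ell_i(v)+2$, or $\ell_i(u)>\ell_i(v)$ and $u$ is not top.
\end{claim}
\begin{proof}
Let $j=3-i$. Since $v$ is top, in both cases
\[
\ell_j(v)-\ell_j(u)=\bigl(3h-\ell_1(u)-\ell_2(u)\bigr)+\bigl(\ell_i(u)-\ell_i(v)\bigr)\ge2 .
\]
So $(v,u)$ is $j$-saturated, and $f(u,v)=f_i(u,v)-f_j(v,u)<C-(C-1)=1$.
\end{proof}

\begin{proof}[Proof of Invariant~\ref{inv}]
Initially no arc is steep. Consider a step of a type-$i$ packet at $v$. Only three kinds of steps change flows or the counters $n_i$.
\begin{itemize}
\item \underline{Push to $u$:} Only $(u,v)$ loses flow. It is not $i$-steep, because $\ell_i(u)<\ell_i(v)$.
\item \underline{Backtrack to $u$:} Again only $(u,v)$ loses flow. Before the step it is heavy and $v$ is top, so it is not $i$-steep by Claim~\ref{clm:key}.
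\item \underline{Advance:} Before the step $v$ is not top, and its current arc is $i$-saturated if its head has a smaller label $\ell_i$. Together with the invariant, this shows that every arc $(v,w)$ with $\ell_i(w)<\ell_i(v)$, up to and including the current arc, is $i$-saturated. This suffices if $\ell_i(v)$ does not change.

If $\ell_i(v)$ increases, the current arc was the last one. So all arcs from $v$ to vertices below its old label are $i$-saturated, and these are exactly the $i$-steep arcs leaving $v$ afterwards. An arc $(w,v)$ that is $i$-steep afterwards had $\ell_i(w)\ge\ell_i(v)+2$ before, so it is $i$-saturated too. Finally, if $v$ becomes top, this makes no further arc of either type steep.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}[Inflow of Top Vertices]\label{lem:top}
No heavy arc enters a vertex of $A$. Moreover, the tolls left at any vertex $v$ sum to at most $8d(v)$.
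\end{lemma}
\begin{proof}
Let $v$ be top and consider a step that increases $f(u,v)$. If it is a type-$i$ push, then $u$ is not top and $\ell_i(u)>\ell_i(v)$. By Claim~\ref{clm:key}, applied after the step, $(u,v)$ is then not heavy. If it is a backtrack, then $f(u,v)\le-1$ before the step and $f(u,v)\le0$ after it.

Hence, once $v$ is top, no arc into $v$ becomes heavy, and the flow on a heavy arc into $v$ never increases. A vertex is pruned only when it is top and no heavy arc enters it, which proves the first statement.

For the second, fix an arc $(u,v)$. It carries at most $2C$ when $v$ becomes top. Each backtrack from $v$ that uses it lowers $f(u,v)$ by the moved mass $s'=s-\tau(s)$ and leaves $f(u,v)\ge0$. So these masses $s'$ sum to at most $2C$. Since $s'\ge s/2$, each toll is at most $4s'/C$, and the tolls for this arc sum to at most $8$.
\end{proof}

Next we use the expansion of $G$ to show that type $2$ alone cannot make a vertex top.

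\begin{lemma}[Height of the Second Labeling]\label{lem:height}
At all times $\ell_2(v)<2h$ for every $v$. Consequently, every top vertex has $\ell_1(v)>h$ and is active.
\end{lemma}
\begin{proof}
Let $T_j=\{v:\ell_2(v)\ge j\}$. By Observation~\ref{obs}, $h\vol(T_h)\le\sum_v n_2(v)\le hm$. So $\vol(T_j)\le m$ for all $j\ge h$.

Fix $j>h$, and let $y$ be the number of edges between $T_j$ and $T_{j-1}\setminus T_j$. At least $\phi\vol(T_j)$ arcs leave $T_j$, and all but $y$ of them are $2$-saturated by Invariant~\ref{inv}. Each vertex $v$ creates at most $30d(v)$ mass of type $2$. Considering the net $f_2$-outflow of $T_j$, we get
\[
30\vol(T_j)\ge(C-1)\bigl(\phi\vol(T_j)-y\bigr)-Cy\ge(C-1)\phi\vol(T_j)-2Cy .
\]
By \eqref{eq:par}, $y\ge\phi\vol(T_j)/4$, and so $\vol(T_{j-1})\ge(1+\phi/4)\vol(T_j)$. If $T_{2h}$ were nonempty, we would obtain $\vol(T_h)\ge(1+\phi/4)^h\ge2m$, a contradiction.
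\end{proof}

\subsection{Analysis of Expansion and Runtime}

Consider the state after a deletion has been processed, and let $H=(G\setminus D)[V\setminus A]$. Fix $S\subseteq V\setminus A$ with $\vol(S)\le m$. Let $b$ be the number of edges of $H$ leaving $S$, and let $I$ be the set of inactive vertices of $S$. We use $f_1$ to bound the volume of $I$, and then $f$ to bound the rest.

\begin{claim}\label{clm:inactive}
$\vol(I)\le 8b/\phi$.
\end{claim}
\begin{proof}
Assume $I\ne\emptyset$ and let $S_j=\{v\in S:\ell_1(v)\le j\}$, so that $I\subseteq S_0$. By \eqref{eq:par}, there is some $j\in\{0,\dots,h-1\}$ with
\[
\vol(S_{j+1}\setminus S_j)\le\phi\vol(S_j)/8 .
\]
Split the edges of $G$ leaving $S_j$ into three classes: $x$ deleted edges, $z$ undeleted edges whose outer endpoint has $\ell_1\ge j+2$, and $y$ others. Then $x+y+z\ge\phi\vol(S_j)$.

The outer endpoint of an edge in the last class has $\ell_1\le h$, so it is not in $A$ by Lemma~\ref{lem:height}. It lies in $S_{j+1}\setminus S_j$, or else the edge is counted by $b$. Thus
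\begin{equation}\label{eq:y}
y\le b+\phi\vol(S_j)/8 .
\end{equation}

No vertex of $S_j$ is top, again by Lemma~\ref{lem:height}. So mass is left at $v\in S_j$ only by settling, at most $d(v)$ in total, and by advances, at most
\begin{equation}\label{eq:adv}
\bigl(n_1(v)+n_2(v)\bigr)/h\le(3h+2)\,d(v)/h\le4d(v)
\end{equation}
in total. The net $f_1$-outflow of $S_j$ is therefore at least $2Cx-5\vol(S_j)$. It is also at most $Cx-(C-1)z+Cy$, because the edges of the second class are $1$-saturated towards $S_j$. Comparing the two bounds gives $(C-1)(x+z)\le Cy+5\vol(S_j)$. Adding $(C-1)y$ to both sides, we obtain
\[
(C-1)\phi\vol(S_j)\le2Cy+5\vol(S_j).
\]
By \eqref{eq:par}, $y\ge\phi\vol(S_j)/4$. Now \eqref{eq:y} yields $b\ge\phi\vol(S_j)/8\ge\phi\vol(I)/8$.
\end{proof}

\begin{claim}\label{clm:emit}
For every $v\notin A$, the net $f$-outflow of $v$ along the edges of $H$ is at least $30a(v)-15d(v)$.
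\end{claim}
\begin{proof}
Let $k$ be the number of deleted edges at $v$. The mass created at $v$ is $2Ck+30a(v)$. The mass left at $v$ is at most
\begin{itemize}
\item $d(v)$ from settling,
\item $4d(v)$ from advances, as in \eqref{eq:adv},
\item $8d(v)$ from tolls, by Lemma~\ref{lem:top}, and
\item $m\cdot(1/m)\le d(v)$ from drops.
\end{itemize}
No prune step has occurred at $v$. So the net outflow of $v$ in $G$ is at least $2Ck+30a(v)-14d(v)$. The deleted edges carry at most $2Ck$ out of $v$. By Lemma~\ref{lem:top}, the undeleted edges from $v$ to $A$ carry at most $d(v)$ out of $v$. Subtracting these two amounts proves the claim.
\end{proof}

\begin{lemma}[Correctness]\label{lem:correct}
After every deletion, each set $S\subseteq V\setminus A$ with $\vol(S)\le m$ has at least $\phi\vol(S)/25$ leaving edges in $H$.
\end{lemma}
\begin{proof}
Sum Claim~\ref{clm:emit} over $S$. Edges inside $S$ cancel and $|f|\le2C$, so
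\[
2Cb\ge30\vol(S\setminus I)-15\vol(S)=15\vol(S)-30\vol(I).
\]
By Claim~\ref{clm:inactive} and $C\le63/\phi$,
\[
\vol(S)\le\frac{2C}{15}\,b+2\vol(I)\le\frac{8.4\,b}{\phi}+\frac{16\,b}{\phi}\le\frac{25\,b}{\phi}.\qedhere
\]
\end{proof}

\begin{lemma}[Worst-Case Runtime and Recourse]\label{lem:time}
Every deletion takes time $O(\log m/\phi^2)$ and adds at most $124C$ vertices to $A$.
\end{lemma}
\begin{proof}
A deletion creates at most $124C$ packets, and each prunes at most one vertex. Consider one packet, of type $i$. It makes at most $h$ advances. A backtrack requires mass at least $1/m$ and multiplies the mass by at most $1-1/C$, so the packet makes at most $C\ln m+1$ backtracks.

To count pushes, follow the label $\ell_i$ of the vertex holding the packet. It starts at $3h$ or below and is never negative. A push lowers it by at least $1$. An advance raises it by at most $1$, and by Claim~\ref{clm:key} so does a backtrack. Hence there are at most $4h+C\ln m+1$ pushes. Every other step ends the packet.

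So a packet makes $O(\log m/\phi)$ steps. Each step changes $O(1)$ numbers of $O(\log m)$ bits and $O(1)$ entries in the lists of heavy arcs, and takes constant time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item 1 is Lemma~\ref{lem:time}. For item 2, all vertices of $A$ are active by Lemma~\ref{lem:height}, and each type-$1$ packet settles at most once. Therefore $\vol(A)\le\sum_v a(v)\le4Ct\le252\,t/\phi$. Item 3 follows from Lemma~\ref{lem:correct}: one side of any cut of $H$ has initial volume at most $m$, and degrees in $H$ are at most those in $G$.
\end{proof}

\section{Faster Pruning via Expander Covers}\label{sec:fast}

In this section we prove Theorem~\ref{thm:fast}. We first reduce pruning $G$ to pruning an auxiliary expander, and then construct one such expander for each row of the theorem.

\subsection{Pruning a Cover}

\begin{definition}[Cover]
A \emph{$(\psi,\Delta,c,L)$-cover} of $G$ consists of a $\psi$-expander $X$ of maximum degree at most $\Delta$, a map $\pi:V(X)\to V$, and a \emph{piece} $R_{pq}$ for each edge $pq$ of $X$. The piece $R_{pq}$ is a connected subgraph of $G$ that contains $\pi(p)$ and $\pi(q)$ and has at most $L$ edges. Every edge of $G$ must lie in at least one and at most $c$ pieces.
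\end{definition}

\begin{lemma}\label{lem:cover}
Given a $(\psi,\Delta,c,L)$-cover, one can deterministically maintain, for $\psi|E(X)|/(10^4c)$ deletions, a decremental $\psi/(52cL)$-expander $W\subseteq G\setminus D$ that is initially $G$. Every deletion removes $O(c\Delta L/\psi)$ edges from $W$ and takes time $O(c\log|E(X)|/\psi^2+c\Delta L/\psi)$. Initialization takes time linear in the size of the cover.
\end{lemma}
\begin{proof}
Run Theorem~\ref{thm:main} on $X$. When an edge $e$ of $G$ is deleted, delete from $X$ the at most $c$ remaining edges whose pieces contain $e$. Call an edge of $X$, and its piece, \emph{live} if it is undeleted and neither endpoint is pruned. Let $W$ be the union of the live pieces. We maintain $W$ by counting the live pieces that contain each edge and each vertex. A deletion kills $O(c\Delta/\psi)$ pieces, which gives the time and recourse bounds.

Now consider a cut $(S,V(W)\setminus S)$ of $W$ with $b$ edges. At most $cb$ live pieces contain a cut edge, and every other live piece lies entirely on one side. Let $Y$ be the set of unpruned vertices $p$ of $X$ with $\pi(p)\in S$. Exchanging the two sides if necessary, we have $\vol_X(Y)\le|E(X)|$, with volume measured in the initial graph $X$. The piece of a live edge leaving $Y$ contains a cut edge. So Lemma~\ref{lem:correct} gives $\vol_X(Y)\le25cb/\psi$.

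A live piece inside $S$ belongs to an edge of $X$ inside $Y$, so there are at most $\vol_X(Y)$ such pieces. Hence at most $cb+25cb/\psi$ live pieces meet $S$, and
\[
\vol_W(S)\le2L\,(cb+25cb/\psi)\le52\,cLb/\psi.\qedhere
\]
\end{proof}

\subsection{Constructing Covers}

\paragraph{The split graph.} We use a standard degree reduction (see e.g.\ \cite{BBP22}). The vertices of the \emph{split graph} $G'$ are the $2m$ arcs of $G$. For each $v\in V$, join the arcs leaving $v$ by the expander of Fact~\ref{f:exp}, which we call the \emph{gadget} of $v$. For each edge of $G$, join its two arcs. Contracting the gadgets recovers $G$.

The graph $G'$ has degree $O(1)$ and edge expansion $\Omega(\phi)$. Indeed, take a cut of $G'$ with $b$ edges and move every gadget to the side holding its majority. This moves $O(b)$ vertices and gives a cut of $G$ with $O(b)$ edges, one side of which has volume $O(b/\phi)$. So one side of the original cut has $O(b/\phi)$ vertices.

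\paragraph{Segments.} Take a closed walk in $G$ that traverses every arc exactly once. Let $k=\lceil1/\phi\rceil$ and $r=2\lfloor m/k\rfloor=\Theta(\phi m)$. Cut the walk into consecutive \emph{segments} $Q_1,\dots,Q_r$, each with between $k$ and $2k$ arcs, and let $\pi(p)$ be the first vertex of $Q_p$. Every edge of $G$ lies on one or two segments.

\begin{claim}\label{clm:route}
Let $M$ be a set of pairs from $[r]$ in which each index occurs $O(1)$ times. There are $\pi(p)$--$\pi(q)$ paths in $G$, one for each $pq\in M$, of length at most $L_0=O(\log m/\phi)$, such that each edge lies on at most $c_0=O(\log m)$ of them. They can be found in deterministic polynomial time.
\end{claim}
\begin{proof}
We use randomized rounding with conditional expectations \cite{Rag88}. Apply Fact~\ref{f:lr} to $G'$. Independently for each $pq\in M$, pick uniformly random arcs $x$ of $Q_p$, $y$ of $Q_q$, and $w$ of $G$. Walk along $Q_p$ from $\pi(p)$ to the tail of $x$, follow the images of $P_{xw}$ and $P_{wy}$ in $G$, and walk back along $Q_q$ to $\pi(q)$. Shortcut this walk to a path. Its length is $O(\log m/\phi)$.

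Let $N_e$ be the number of these paths that contain the edge $e$. The segments contribute $O(1)$ to $N_e$. Each pair of arcs is chosen as $(x,w)$ or as $(w,y)$ an expected $O(1/(km))$ times. By Fact~\ref{f:lr},
\[
\mathbb E[N_e]\le O(1)+O\Bigl(\frac1{km}\cdot\frac{m\log m}{\phi}\Bigr)=O(\log m).
\]
Since $N_e$ is a sum of independent indicators, $\mathbb E\bigl[\sum_e2^{N_e}\bigr]\le\sum_e\exp(\mathbb E[N_e])\le m^{O(1)}$. The conditional expectations of this sum can be computed by a product formula. We can thus fix the paths one at a time without increasing the expectation, and in the end every $N_e$ is $O(\log m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
In each case we construct a cover and apply Lemma~\ref{lem:cover}.

\underline{Row (a):} Let $X=G'$ and map each arc to its tail. The piece of an edge in the gadget of $v$ is the single vertex $v$. The piece of any other edge is the corresponding edge of $G$. This is an $(\Omega(\phi),O(1),1,1)$-cover with $|E(X)|=\Theta(m)$.

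\underline{Row (b):} Let $X$ be the expander of Fact~\ref{f:exp} on $[r]$, and route its edges by Claim~\ref{clm:route}. Let $R_{pq}$ be the union of $Q_p$, $Q_q$ and the path for $pq$. This is an $(\Omega(1),O(1),O(\log m),O(\log m/\phi))$-cover with $|E(X)|=\Theta(\phi m)$.

\underline{Row (c):} We build $X$ on $[r]$ by Fact~\ref{f:krv}. To answer a bisection, let $Y$ and $Z$ be the still unmatched indices on its two sides, with $|Y|=|Z|=s$. Consider the flow problem on $G$ with one unit of supply at $\pi(p)$ for each $p\in Y$, one unit of demand at $\pi(q)$ for each $q\in Z$, and capacity $c_0$ and cost $1$ on every arc. By Claim~\ref{clm:route}, applied to an arbitrary pairing of $Y$ with $Z$, it has a solution of cost at most $sL_0=\tilde O(m)$.

Compute an integral optimum by Fact~\ref{f:mcf} and decompose it into $s$ paths, in time $\tilde O(m)$. At least half of these paths have length at most $2L_0$. Keep those, match the corresponding indices, and repeat. After $O(\log m)$ repetitions the matching is perfect.

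With high probability, the union $X$ of all matchings is an $\Omega(1/\log^2m)$-expander of degree $O(\log^2m)$, and it has $\tilde\Theta(\phi m)$ edges. Every edge of $G$ lies on $O(\log^4m)$ kept paths. Defining the pieces as in row (b) gives a $(\tilde\Omega(1),\tilde O(1),\tilde O(1),\tilde O(1/\phi))$-cover in total time $m^{1+o(1)}$.
\end{proof}

\end{document}
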